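\documentclass{amsart}
\usepackage{amssymb,stmaryrd}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mass}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tu}{\mathsf{t}}
\newcommand{\li}{\mathsf{l}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Flux}{Flux}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumptions}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{On smooth approximation of Lagrangian cycles}
\author{Claude}
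\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Lagrangian integral cycle mod 2 in a closed symplectic manifold is a flat limit of smooth embedded Lagrangian submanifolds whose areas converge to its mass. No singular set and no topological hypothesis are needed. For integer coefficients and an integral symplectic class, we show that the only obstructions to such an approximation by oriented immersed Lagrangians are the homology class and the flux of the cycle. Both obstructions vanish in $\R^{2n}$ and in projective Calabi--Yau surfaces and threefolds, so in the latter the Lagrangian Plateau problem of Schoen and Wolfson has no Lavrentiev gap. In $\C\mathbb{P}^3$ the flux does obstruct approximation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main theorems and corollaries}

An integral cycle is a limit of smooth submanifolds of nearly the same area as soon as its homology class has a smooth representative. This was shown by Almgren, Browder, Caldini and De Lellis \cite{ABCD}, and by Caldini \cite{Cal} for coefficients mod 2. Here we answer the corresponding question under the Lagrangian constraint: which Lagrangian cycles are limits, with convergence of area, of smooth Lagrangian submanifolds?

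\begin{assumptions}\label{a:1}
$(\M,\omega)$ is a connected symplectic manifold of dimension $2n\geq4$. It is either closed, with an arbitrary Riemannian metric, or the standard $\R^{2n}$. Currents have compact support and coefficients in $G=\Z$ or $G=\Z_2$. When $G=\Z$, and only then, we assume that $[\omega]$ is an integral class, possibly after multiplying $\omega$ by a constant.
\end{assumptions}

An $n$-dimensional integral current, or integral current mod 2, is \emph{Lagrangian} if almost all of its approximate tangent planes are Lagrangian. An \emph{immersed Lagrangian} is a smooth immersion $f:L\to\M$ of a closed, possibly disconnected, $n$-manifold with $f^*\omega=0$. Its area is counted with multiplicity.

\begin{thm}\label{t:mod2}
There is a constant $C$, depending only on $\M$, with the following property. Let $T$ be any $n$-dimensional integral cycle mod 2 in $\M$, let $N(T)$ be the set where its tangent plane is not Lagrangian, and let $\varepsilon>0$. Then there is a closed smooth embedded Lagrangian submanifold $\Sigma$ such that
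\begin{enumerate}
\item $\mathcal H^n(\Sigma)\leq \Mass(T)+C\,\|T\|(N(T))+\varepsilon$;
\item $\cur{\Sigma}-T=\partial Q$ for an integral current $Q$ mod 2 with $\Mass(Q)<\varepsilon$.
\end{enumerate}
In particular $\mathcal H^n(\Sigma)\leq\Mass(T)+\varepsilon$ if $T$ is Lagrangian, and every class in $H_n(\M,\Z_2)$ contains a smooth embedded Lagrangian.
\end{thm}

With integer coefficients there is an invariant finer than homology. If $T=\partial Q$ is Lagrangian, then $Q\res\omega$ is a real $(n-1)$-cycle. Its class
\[
\Flux(T)\in H_{n-1}(\M,\R)\big/\big([\omega]\cap H_{n+1}(\M,\Z)\big)
\]
depends only on $T$. The subgroup in the denominator is discrete.

\begin{thm}\label{t:int}
For a Lagrangian integral cycle $T$ in a class $\tau\in H_n(\M,\Z)$, the following are equivalent.
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there are an oriented immersed Lagrangian $f:L\to\M$ and an integral current $Q$ with
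\[
\area(f)\leq\Mass(T)+\varepsilon,\qquad f_\sharp\cur L-T=\partial Q,\qquad \Mass(Q)<\varepsilon .
\]
\item[(b)] $T$ is a flat limit of oriented immersed Lagrangians, with no bound on their areas.
\item[(c)] The class $\tau$ contains oriented immersed Lagrangians $L_j$ with $\Flux(T-L_j)\to0$.
\end{enumerate}
If $n$ is odd, the map $f$ in (a) can be chosen to be an embedding.
\end{thm}

Even when (c) fails, $T$ is a limit of Lipschitz Lagrangian cycles with convergence of area; see Proposition \ref{p:lip}. In many cases (c) is automatic.

\begin{corollary}\label{c:criteria}
A Lagrangian integral cycle $T$ in the class $\tau$ satisfies (a) in each of the following cases:
\begin{enumerate}
\item $\M=\R^{2n}$;
\item $n=2$ and $\langle c_1(\M),\tau\rangle=0$, a condition which is also necessary;
\item $n=3$ and $c_1(\M)=0$ in $H^2(\M,\Z)$;
\item $\tau$ contains an oriented immersed Lagrangian, and the Chern classes $c_{2i+1}(\M)$ with $4i+2<n$ are torsion.
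\end{enumerate}
\end{corollary}

The condition on Chern classes in (4) holds for Calabi--Yau manifolds with $n\leq6$, and for tori and hyperk\"ahler manifolds of any dimension. It cannot be dropped: Theorem \ref{t:sharp} shows that the literal Lagrangian version of the theorem of \cite{ABCD} is false in $\C\mathbb P^3$. The next statement follows at once from the three above.

\begin{thm}[Absence of Lavrentiev gaps]\label{t:Lav}
Let $\M$ be closed and $\tau\in H_n(\M,G)$. Let $\Mass_{\rm Lag}$, $\Mass_{\rm Imm}$ and $\Mass_{\rm Emb}$ be the infima of mass, or area, among the Lagrangian cycles, the immersed Lagrangians and the embedded Lagrangians in $\tau$.

If $G=\Z_2$, the three numbers are finite and equal. If $G=\Z$ and one of the conditions (2)--(4) of Corollary \ref{c:criteria} holds, then $\Mass_{\rm Lag}=\Mass_{\rm Imm}$, and both equal $\Mass_{\rm Emb}$ when $n$ is odd.
\end{thm}

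\begin{remark}
Let $\M$ be a projective Calabi--Yau threefold, with a Ricci-flat metric in an integral K\"ahler class and a holomorphic volume form $\Omega$ of comass one. Then $\tau$ contains a special Lagrangian integral current if and only if the infimum of the volumes of \emph{smooth embedded} oriented Lagrangians in $\tau$ equals $|\int_\tau\Omega|$. One implication is the compactness theorem for integral currents, and the other is Theorem \ref{t:Lav}.
\end{remark}

The proofs use a density theorem for maps, which holds for every $\omega$.

\begin{thm}\label{t:maps}
Let $L$ be a closed smooth $n$-manifold and let $f:L\to\M$ be a Lipschitz map with $f^*\omega=0$ almost everywhere and $f^*T\M\cong TL\otimes\C$. Then there are smooth Lagrangian immersions $f_j:L\to\M$, with uniformly bounded Lipschitz constants, such that $f_j\to f$ uniformly and $df_j\to df$ in measure.
\end{thm}

\begin{remark}
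Theorems \ref{t:mod2} and \ref{t:int} give no control on the topology of the approximating Lagrangians, on their Hamiltonian isotopy classes, or on the supremum of their Lagrangian angles. We do not treat integer coefficients when no multiple of $[\omega]$ is integral.
\end{remark}

\subsection{Motivation and overview of the proof}\hfill

\medskip\noindent\textbf{Previous literature}\smallskip

\noindent
Schoen and Wolfson \cite{SW1,SW2} proposed to find minimal and special Lagrangians by minimizing area among the Lagrangians in a homology class. To obtain a minimizer one passes to Lagrangian currents or to weakly Lagrangian maps. Such currents are also the weak objects in Li's variational approach to the Thomas--Yau conjecture \cite{Li}. Already minimizers among Lagrangian spheres can have conical singularities \cite{Wol}, so regularity theory cannot be expected to identify the weak problem with the smooth one. The approximation theorems of \cite{ABCD,Cal,CS,LSW} make this identification when there is no constraint, but their constructions do not preserve the Lagrangian condition.

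On the symplectic side, the $h$-principle of Gromov and Lees \cite{Gro,Lees} produces Lagrangian immersions uniformly close to a given map, with no estimate on their area. Lagrangian cobordism groups were computed by Audin \cite{Aud}, and Appendix \ref{s:app} is a twisted version of part of those computations. For $n=2$, it is known that every mod 2 class contains an embedded Lagrangian \cite{DHL}, and Qiu \cite{Qiu} filled curves in $\R^4$ by nonorientable Lagrangian surfaces of controlled area.

We also use the idea, due to Gromov \cite{GroCC} and Young \cite{You}, of combining the deformation theorem with a horizontal map on a skeleton. It was developed for metric spaces by Basso, Wenger and Young \cite{BWY}. The cancellation of sheets in Section \ref{s:proof} is in the spirit of White \cite{Wh84}.

\medskip\noindent\textbf{Differences with the unconstrained problem and new constructions}\smallskip

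\noindent
Both geometric steps of \cite{ABCD,Cal} have to be replaced. The first is polyhedral approximation. The methods of \cite{You,BWY} apply to currents in the Heisenberg group, but a Lagrangian current need not lift to that group in any ball, since it may contain loops of nonzero action at all places and scales. We record this failure in a real $(n-1)$-chain and correct it with thin Lagrangian tubes. A tube carrying flux $a$ has area of order $|a|^{1/2}$, so a bound on the mass of the real chain is not enough. Lemma \ref{l:sqrt} bounds the sum of the square roots of its coefficients, and Lemma \ref{l:tubes} assembles the tubes at that cost.

The second step is to hide the topology of a smooth representative by squeezing it onto a skeleton. Symplectic maps preserve volume and cannot do this. We collapse the parametrization instead, and recover an immersion from Theorem \ref{t:maps}. That theorem rests on a uniform version of the $h$-principle, applied at a very small scale.

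\medskip\noindent\textbf{Outline of the proof}\smallskip

\noindent
We replace most of $T$ by small flat Lagrangian pieces and close them up with a Lipschitz Lagrangian chain of small area (Proposition \ref{p:lip}). The resulting cycle is then parametrized, with no increase of area, by a manifold satisfying the bundle condition of Theorem \ref{t:maps}. This is always possible mod 2. Over $\Z$ it depends on the class of the cycle in a prequantum circle bundle, and this class is determined by $\tau$ and by the flux.

Section \ref{s:prelim} collects preliminaries and Section \ref{s:local} contains the local constructions. Section \ref{s:GMT} proves the two approximation results and Section \ref{s:proof} the main theorems. Section \ref{s:opt} discusses their sharpness.

\section{Notation and preliminary results}\label{s:prelim}

Constants $C$ depend only on $\M$, with its symplectic form and metric, unless stated otherwise.

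\subsection{Currents}
We follow \cite{Fed}. Embed $\M$ isometrically in $\R^N$. Fix tubular neighborhoods $\mathcal U_0\Subset\mathcal U$ with nearest point retraction $\rho$, and extend $\omega$ to $\mathcal U$ as $\rho^*\omega$. If $\M=\R^{2n}$, take $\mathcal U_0=\mathcal U=\M$. Fillings built in $\mathcal U$ are pushed to $\M$ by $\rho$ without further comment. We have $\partial(Q\res\omega)=(\partial Q)\res\omega$, and an integral $n$-current $T$ is Lagrangian exactly when $T\res\omega=0$. By the isoperimetric inequality, a cycle of small flat norm bounds a current of small mass.

For small $s>0$, let $\mathcal K_s$ be the complex formed by the cubes of the grid $s\Z^N$ that meet $\mathcal U_0$. Let $C_j$ be its group of cellular $j$-chains and $c_\sigma$ the center of a cell $\sigma$. We write $|a|$ for the sum of the absolute values of the coefficients of a chain $a$.

We use the deformation theorem \cite[4.2.9 and 4.2.26]{Fed} in the following form. Let $R$ be an integral $j$-current, possibly mod 2, supported near $\M$ and with cellular boundary. Then $R=R'+\partial Q$, where $R'$ is cellular, both terms are supported within distance $Cs$ of the support of $R$, and
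\begin{equation}\label{e:FF}
s^j|R'|+s^{-1}\Mass(Q)\leq C\big(\Mass(R)+s\,\Mass(\partial R)\big).
\end{equation}

\subsection{Isotropic maps}
Let $\lambda=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$ on $\R^{2n}$. The Heisenberg group $\He=\R^{2n}\times\R$ carries the contact form $dz-\lambda$ and the Carnot--Carath\'eodory distance. We fix, for each point of $\M$, a Darboux chart centered there, with uniform size and uniform bounds on all derivatives.

A Lipschitz map $f$ into $\M$ is \emph{isotropic} if, locally and in Darboux charts, it lifts to a Lipschitz map into $\He$. Local lifts are unique up to vertical translation. On a manifold or a simplex this is equivalent to $f^*\omega=0$ almost everywhere, the lift being given by $dz=f^*\lambda$. Isotropy is preserved by restriction and by precomposition with Lipschitz maps. A map on a finite complex is isotropic if it is so on each simplex.

\begin{thm}[Wenger--Young \cite{WY}, after Gromov \cite{GroCC}]\label{t:WY}
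If $A\subset\R^j$ and $j\leq n$, every $K$-Lipschitz map $A\to\He$ has a $C(n)K$-Lipschitz extension to $\R^j$.
\end{thm}

A \emph{formal Legendrian immersion} of a domain in $\R^n$ is a smooth pair $(u,\Phi)$, where $u=(p,z)$ takes values in $\He$ and $\Phi$ takes values in the injective linear maps $\R^n\to\R^{2n}$ with Lagrangian image. It is \emph{holonomic} where $dz=p^*\lambda$ and $\Phi=dp$.

\begin{thm}[Gromov \cite{Gro}; see {\cite[\S16.1]{EM}}]\label{t:h}
A formal Legendrian immersion that is holonomic near a compact domain $D$ is homotopic to a holonomic one through formal Legendrian immersions, by a homotopy fixed near $D$.
\end{thm}

\begin{thm}[Polterovich \cite{Pol}]\label{t:Pol}
A transverse double point of an immersed Lagrangian can be removed by replacing the two sheets, in a ball of any small radius $t$, with a Lagrangian handle of area $O(t^n)$. If $n$ is odd, the handle can be chosen compatible with given orientations of the sheets.
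\end{thm}

\subsection{Prequantization and flux}
Let $G=\Z$, and let $e\in H^2(\M,\Z)$ lift $[\omega]$. There is a principal $\R/\Z$-bundle $\pi:Y_1\to\M$ with Euler class $\pm e$ and a connection form $\alpha$ with $d\alpha=-\pi^*\omega$. Put $Y_k=Y_1/(k^{-1}\Z/\Z)$. Over a Darboux chart, $(Y_k,\alpha)$ is an open subset of $\He/k^{-1}\Z$. A map into $Y_k$ is \emph{horizontal} if it is Lipschitz for the Carnot--Carath\'eodory distance; its projection is then isotropic. Using the coverings $Y_k\to Y_{tk}$, we replace $k$ by a multiple whenever convenient. In the Gysin sequence
\begin{equation}\label{e:Gysin}
H_{n+1}(\M,\Z)\xrightarrow{\ \pm ke\,\cap\ }H_{n-1}(\M,\Z)\xrightarrow{\ \pi^!\ }H_n(Y_k,\Z)\xrightarrow{\ \pi_*\ }H_n(\M,\Z),
\end{equation}
passing from $Y_k$ to $Y_{tk}$ turns $\pi^!\gamma$ into $\pi^!(t\gamma)$.

\begin{lem}\label{l:flux}
Let $P$ be a singular $n$-cycle in $Y_k$ with horizontal simplices and null-homologous projection. Then the flux of $\pi_\sharp P$ is rational. If it vanishes, $P$ is null-homologous in some $Y_{tk}$.
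\end{lem}

\begin{proof}
By \eqref{e:Gysin}, $P=\pi^{-1}(\gamma)+\partial Q$ as currents, for a smooth cycle $\gamma$ and an integral current $Q$. For every closed $(n-1)$-form $\xi$ on $\M$,
\[
0=P(\alpha\wedge\pi^*\xi)=\pm k^{-1}\gamma(\xi)-\pi_\sharp Q(\omega\wedge\xi).
\]
So the flux is $\pm[\gamma]/k$. If it vanishes, then $[\gamma]$ lies in $ke\cap H_{n+1}(\M,\Z)$ up to an element of finite order $t$, and $\pi^!(t[\gamma])=0$ in $Y_{tk}$.
\end{proof}

\begin{lem}\label{l:BS}
Every immersed Lagrangian is a smooth limit of immersed Lagrangians that lift horizontally to some $Y_k$.
\end{lem}

\begin{proof}
The class $f^*e$ is torsion, so $f^*Y_k$ has a section for some $k$. This section pulls $\alpha$ back to a closed form $\theta$. Replacing $f$ by the graph of a small closed form in a Weinstein neighborhood, we can make $[\theta]$ rational. For a suitable $t$ its periods lie in $(tk)^{-1}\Z$, and a change of section in $Y_{tk}$ makes $\theta=0$.
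\end{proof}

\begin{lem}\label{l:hor}
A continuous map from a finite $n$-dimensional complex to $Y_k$ that is horizontal on a subcomplex is homotopic, relative to that subcomplex, to a horizontal map.
\end{lem}

\begin{proof}
Subdivide finely, keep the map on the vertices and on the subcomplex, and extend over the other simplices by Theorem \ref{t:WY}, in order of dimension. Parametrize each simplex by the standard one. By induction, the Lipschitz constants tend to zero uniformly with the mesh. So the new map is uniformly close to the old one.
\end{proof}

\section{Local fillings and thin tubes}\label{s:local}

In this section $k$ is a large integer and $s=k^{-1/2}$.

\subsection{Admissible chains}
An \emph{admissible simplex} is an isotropic map $\Delta^j\to\M$ if $G=\Z_2$, and a horizontal map $\Delta^j\to Y_k$ if $G=\Z$. Admissible simplices generate a complex $\cS_*$ of singular chains with coefficients in $G$. A chain $P\in\cS_j$ induces a current $\cur P$ in $\M$. We write $\area(P)$ for the sum of the areas in $\M$ of its simplices, counted with multiplicity.

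The \emph{action} of a $1$-cycle lying over a Darboux chart is the integral of $\lambda$ on it. For $G=\Z$ it belongs to $s^2\Z$, and it vanishes on boundaries of admissible chains over the chart.

\begin{definition}
Let $x\in\M$. A chain or current supported in, or over, the ball $B_{Ks}(x)$ is \emph{$K$-bounded at $x$} if it is one of the following:
\begin{itemize}
\item an admissible chain $P$ with $|P|\leq K$, whose simplices project to $Ks$-Lipschitz maps;
\item a cellular chain $a$ with $|a|\leq K$;
\item a $j$-current of mass at most $Ks^j$.
\end{itemize}
\end{definition}

When we speak of filling a $0$-cycle, we assume that its total multiplicity is zero.

\begin{lem}\label{l:fill}
For every $K$ there is $K'$ such that the following holds for small $s$. Let $P\in\cS_j$, with $j\leq n-1$, be a cycle which is $K$-bounded at $x$. If $G=\Z$ and $j=1$, assume that its action is zero. Then $P$ bounds an admissible chain which is $K'$-bounded at $x$.
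\end{lem}

\begin{proof}
Dilate the Darboux chart at $x$ by $s^{-1}$. Admissible simplices become projections to $\He/\Gamma$ of Lipschitz simplices in $\He$, where $\Gamma=\Z$ if $G=\Z$ and $\Gamma=\R$ if $G=\Z_2$. Let $X$ be the $\Delta$-complex formed by the simplices of $P$ and their faces. Lift each vertex $v$ to a point $\hat v\in\He$ with $0\leq z<1$. The lift of an edge from $v$ to $w$ that starts at $\hat v$ ends at a vertical translate of $\hat w$. These translations form a cocycle $c\in Z^1(X,\Gamma)$, bounded in terms of $K$.

We claim that there is a finite $\Delta$-complex $X'\supset X$ of dimension at most $j+1$, in which $P=\partial P'$ and to which $c$ extends as a cocycle $c'$. Moreover $X'$, $P'$ and $c'$ are bounded in terms of $K$. Let $EX$ be a contractible simplicial set containing $X$, and write $B\Lambda$ for the nerve of a group $\Lambda$.

If $G=\Z$, the graph of $c$ embeds $X$ in $EX\times B\Z$, which has the homology of a circle. By hypothesis $P$ bounds there. We take for $X'$ a finite subcomplex containing $X$ and a filling. The bounds follow because there are only finitely many triples $(X,P,c)$.

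If $G=\Z_2$, let $\Lambda=\operatorname{Hom}(Z^1(X,\Z),\Z)$ and let $c_0\in Z^1(X,\Lambda)$ be the tautological cocycle. Then $c=h\circ c_0$ for a linear map $h:\Lambda\otimes\R\to\R$, bounded in terms of $K$. The map of tori $B\Lambda\to B(\frac12\Lambda)$ vanishes on reduced mod 2 homology. So $P$ bounds in a finite subcomplex $X'$ of $EX\times B(\frac12\Lambda)$ that depends only on $(X,P)$. Composing the tautological cocycle of $B(\frac12\Lambda)$ with $h$ gives $c'$. This proves the claim.

Send the new vertices of $X'$ to the origin, and send the new edges to horizontal geodesics realizing $c'$. By the cocycle condition, the boundary of each new simplex of higher dimension lifts to $\He$. We fill it by Theorem \ref{t:WY}, which applies since $j+1\leq n$. The image of $P'$ is the required chain.
\end{proof}

\subsection{Local chain maps}
A homomorphism on $C_*$ is \emph{local} if it sends each cell $\sigma$ to a chain that is $C$-bounded at $\rho(c_\sigma)$. Bounded cellular cycles have bounded cellular fillings, and bounded cycles of integral or real currents are filled by cones. With Lemma \ref{l:fill}, this lets us construct local chain maps and local chain homotopies cell by cell, in order of dimension.

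Suppose first that $G=\Z$. Send each vertex $\sigma$ to the horizontal lift of a circle of action $s^2$ through $\rho(\sigma)$; this lift is closed in $Y_k$. The difference of two such loops has zero action. So Lemma \ref{l:fill} extends this assignment to a local \emph{tube map}
\[
\tu:C_j\to\cS_{j+1}\quad(j\leq n-1),\qquad \partial\tu=\tu\partial .
\]
Taking cones gives a local map $\Theta$ from $C_j$ to integral $(j+2)$-currents with
\begin{equation}\label{e:Theta}
\partial\Theta\sigma+\Theta\partial\sigma=\cur{\tu\sigma}.
\end{equation}
Since $\tu\sigma$ is isotropic, $\sigma\mapsto(-1)^js^{-2}\,\Theta\sigma\res\omega$ is a local chain map to real normal currents. It sends each vertex to a $0$-current of total multiplicity one, so it is locally homotopic to $\rho_\sharp$. Adding the affine homotopy from $\rho$ to the identity, we obtain $H_1$ with
\begin{equation}\label{e:H1}
(-1)^js^{-2}\,\Theta\sigma\res\omega-\sigma=\partial H_1\sigma+H_1\partial\sigma .
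\end{equation}
The map $H_1$ is local on the cells within distance $Cs$ of $\M$.

To remove the condition on the action from Lemma \ref{l:fill}, we pass to the mapping cone of $\tu$:
\[
\widehat\cS_j=\cS_j\oplus C_{j-2},\qquad \partial(P,b)=(\partial P+\tu b,-\partial b),\qquad \iota(P,b)=\cur P+\Theta b .
\]
By \eqref{e:Theta}, $\iota$ is a chain map to integral currents. A pair is bounded if both of its entries are. For $G=\Z_2$ we simply put $\widehat\cS_*=\cS_*$ and $\iota P=\cur P$.

\begin{lem}\label{l:lift}
Every bounded cycle in $\widehat\cS_j$, $j\leq n-1$, has a bounded filling. Consequently there are a local chain map $\li:C_j\to\widehat\cS_j$, $j\leq n$, sending vertices to points, and a homotopy
\[
\iota\li-\mathrm{id}=\partial H_2+H_2\partial
\]
which is local on the cells within distance $Cs$ of $\M$.
\end{lem}

\begin{proof}
Only the first assertion for $G=\Z$ needs an argument. Let $(P,b)$ be a bounded cycle. If $j=2$, the total multiplicity of $b$ is zero, because $\tu b=-\partial P$ has zero action. So for $j\geq2$ we have $b=\partial a$ with $a$ bounded, and $(P,b)+\partial(0,a)=(P+\tu a,0)$. If $j=1$, we cancel the action of $P$ by adding a bounded multiple of $\partial(0,\sigma)=(\tu\sigma,0)$, where $\sigma$ is a nearby vertex. In all cases Lemma \ref{l:fill} now applies.
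\end{proof}

\subsection{Real chains and their tubes}
Here $G=\Z$. For a real cellular chain $a=\sum a_\sigma\sigma$, define the subadditive quantity
\[
\|a\|=\sum_\sigma\big(|a_\sigma|+|a_\sigma|^{1/2}\big).
\]
Fix an integer $q\geq2$ that annihilates the torsion of $H_{n-2}(\M,\Z)$.

\begin{lem}\label{l:tubes}
Let $a$ be a cellular $(n-1)$-chain with coefficients in $\Z[1/q]$, whose boundary $b$ has integer coefficients. Then, over some $Y_{tk}$, there is an admissible $n$-chain $W$ with $\partial W=\tu b$ and $\area(W)\leq Cs^n\|a\|$.
\end{lem}

\begin{proof}
Let $\tu_i$ be the tube map at scale $q^{-i}s$, with $\tu_0=\tu$. It is defined on the corresponding subdivision of $\mathcal K_s$ and takes values in chains in $Y_{q^{2i}k}$. On a vertex, $\tu_i-q^2\tu_{i+1}$ has zero action. Lemma \ref{l:fill} at scale $q^{-i-1}s$ therefore gives local maps $\mathsf d_i$ of degree two, defined on cells of dimension at most $n-2$, with
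\[
\partial\mathsf d_i+\mathsf d_i\partial=\tu_i-q^2\tu_{i+1}.
\]
A $j$-cell of $\mathcal K_s$ consists of $q^{ij}$ cells of the $i$-th subdivision. So for $x\in C_{n-1}$ and $y\in C_{n-2}$,
\begin{equation}\label{e:thin}
\area(\tu_ix)\leq Cs^nq^{-i}|x|,\qquad \area(\mathsf d_iy)\leq Cs^nq^{-2i}|y| .
\end{equation}

Write $q^{2i}a=a_i+r_i$, where $a_i$ is obtained by rounding each coefficient toward zero. Then $r_i=0$ for large $i$, and $|r_i|\leq\sum_\sigma\min\{1,q^{2i}|a_\sigma|\}$. The chains
\[
x_0=a_0,\qquad x_{i+1}=q^2r_i-r_{i+1},\qquad b_i=\partial r_i=q^{2i}b-\partial a_i
\]
have integer coefficients. They satisfy $\partial x_0=b-b_0$ and $\partial x_{i+1}=q^2b_i-b_{i+1}$. The finite sum $W=\sum_i(\tu_ix_i+\mathsf d_ib_i)$ therefore has boundary
\[
\tu_0(b-b_0)+\sum_i\tu_{i+1}(q^2b_i-b_{i+1})+\sum_i(\tu_i-q^2\tu_{i+1})b_i=\tu_0b .
\]
By \eqref{e:thin}, $\area(W)\leq Cs^n(|a|+\sum_iq^{-i}|r_i|)$. We conclude using the inequality $\sum_{i\geq0}q^{-i}\min\{1,q^{2i}t\}\leq Ct^{1/2}$, valid for $t\geq0$.
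\end{proof}

To produce chains with small $\|a\|$ we intersect currents with a translated dual grid, as in \cite{Wh99}. For a $j$-cell $\sigma$, let $p_\sigma$ be the orthogonal projection onto its oriented direction, and let $B_\sigma$ be the $N$-cube of side $s$ centered at $c_\sigma$. Given a normal current $A$ supported near $\M$, of dimension at least $j$, and $y\in(-s/2,s/2)^N$, put
\[
A_{\sigma,y}=\langle A,p_\sigma,p_\sigma(c_\sigma+y)\rangle\res(B_\sigma+y).
\]
If $A$ has dimension $j$, set $\Pi_yA=\sum_\sigma A_{\sigma,y}(1)\,\sigma$, the sum being over $j$-cells.

The operator $\Pi_y$ fixes cellular chains, and $\partial\Pi_yA=\Pi_y\partial A$ for almost every $y$. To check the last identity, average in $y$ against a product of smooth probability densities on $(-s/2,s/2)$. The coefficient of $\sigma$ becomes $A(w_\sigma)$ for a smooth form $w_\sigma$, and $dw_\sigma=\sum_{\sigma'}[\sigma':\sigma]\,w_{\sigma'}$, as one sees in one variable and then by taking products.

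We write $\mathbb E$ for the uniform average in $y$. The slicing inequality gives $\mathbb E|\Pi_yA|\leq Cs^{-j}\Mass(A)$.

\begin{lem}\label{l:sqrt}
\begin{enumerate}
\item If $A$ is a normal $(n-1)$-current supported in a ball of radius $Ks$, and $m=s^{1-n}\Mass(A)$, then $\mathbb E\|\Pi_yA\|\leq C(K)(m+m^{1/2})$.
\item If $Q$ is an integral $(n+1)$-current, then
\[
\mathbb E\|\Pi_y(s^{-2}Q\res\omega)\|\leq Cs^{-n}\big(\Mass(\partial Q)+s^{-1}\Mass(Q)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
In (1), only $C(K)$ coefficients can be nonzero, and we apply the Cauchy--Schwarz inequality.

In (2), the linear part of $\|\cdot\|$ is bounded by the slicing inequality. The coefficient of an $(n-1)$-cell $\sigma$ is $s^{-2}Q_{\sigma,y}(\omega)$. For almost every $y$, $Q_{\sigma,y}$ is an integral $2$-current. Its boundary consists of $\pm(\partial Q)_{\sigma,y}$ and of further slices along the faces of $B_\sigma+y$. Hence
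\[
\mathbb E\sum_\sigma\Mass(\partial Q_{\sig,y})\leq C\big(s^{1-n}\Mass(\partial Q)+s^{-n}\Mass(Q)\big).
\]
The form $\omega$ is exact on $B_\sigma+y$, so $Q_{\sigma,y}(\omega)$ can be computed on any filling of $\partial Q_{\sigma,y}$ in this cube. The isoperimetric inequality for curves gives $|Q_{\sigma,y}(\omega)|^{1/2}\leq C\,\Mass(\partial Q_{\sigma,y})$. Summing over $\sigma$ proves (2).
\end{proof}

\begin{lem}\label{l:smallflux}
For every sufficiently small $\gamma\in H_{n-1}(\M,\Q)$ there is an admissible $n$-cycle $W$, in some $Y_k$, such that $\cur W$ is null-homologous, $\Flux\cur W=\gamma$, and $\area(W)\leq C|\gamma|^{1/2}$.
\end{lem}

\begin{proof}
By additivity we may assume that $\gamma=t\gamma_0$, where $t>0$ is rational and $\pm\gamma_0$ belongs to a fixed integral basis. For each large $k$, represent $\gamma_0$ by a cycle $b\in C_{n-1}$ with $|b|\leq Cs^{1-n}$. The cycle $\tu b$ has area at most $Ck^{-1/2}$. By \eqref{e:Theta} and \eqref{e:H1}, it projects to a boundary with flux $\pm\gamma_0/k$.

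The greedy algorithm writes $t$ as a finite sum $\sum1/k_i$, with $k_1\geq1/t$ and $k_{i+1}\geq k_i(k_i-1)$. Then $\sum k_i^{-1/2}\leq Ct^{1/2}$, and we add the corresponding tubes in a common $Y_k$.
\end{proof}

\section{Geometric measure theory propositions}\label{s:GMT}

\subsection{Approximation by Lipschitz Lagrangian cycles}

\begin{pro}\label{p:lip}
Let $T$ be an integral $n$-cycle with coefficients in $G$, and assume that it is Lagrangian if $G=\Z$. For every $\varepsilon>0$ there is an admissible cycle $P$, in some $Y_k$ if $G=\Z$, such that
\[
\area(P)\leq\Mass(T)+C\|T\|(N(T))+\varepsilon
\]
and $T-\cur P$ bounds an integral current of mass less than $\varepsilon$.
\end{pro}

\begin{proof}
Fix a small $\eta>0$. Put $T'=T\res(\M\setminus N(T))$ and $m=\|T\|(N(T))+\eta$. Below, $o(1)$ refers to the limit $s=k^{-1/2}\to0$ with all other choices fixed.

\medskip\noindent\textbf{Step 1: flat pieces.}
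By rectifiability, there are finitely many compact sets $K_i\subset\R^n$ and $C^1$ maps $f_i$, from neighborhoods of $K_i$ into Darboux charts, such that $f_i^*\omega$ vanishes at each point of $K_i$ and
\[
\Mass\Big(T'-\sum_i f_{i\sharp}\cur{K_i}\Big)<\eta,\qquad \sum_i\area(f_i|_{K_i})\leq\Mass(T').
\]
After dilating the domains, we may assume $|df_i|\leq1$. Choose $\delta$, the reciprocal of an integer, with $\delta(1+\sum\mathcal L^n(K_i))<\eta$, and put $r=s/\delta$.

For each cube $c$ of the grid $r\Z^n$ that meets $K_i$, let $\ell_c$ be the first order Taylor polynomial of $f_i$, in Darboux coordinates, at a point of $c\cap K_i$. This map is isotropic, so it lifts horizontally when $G=\Z$. Triangulate each $c$ in the standard way at scale $s$, and let $D$ be the admissible chain formed by all the maps $\ell_c|_c$. Its simplices are $Cs$-Lipschitz, and
\begin{equation}\label{e:D}
\area(D)\leq\Mass(T)+o(1),\qquad s^n|\partial D|\leq C\eta .
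\end{equation}
The second bound holds even before any cancellation between different cubes.

On each $c$ we have $|f_i-\ell_c|=o(r)$, uniformly in $c$. The affine homotopy between these two maps gives a current $Q_c$ of mass $o(r^{n+1})$, supported in a ball of radius $Cr$. Its lateral boundary has mass $o(r^n)$. There are $O(r^{-n})$ cubes, and their union exceeds the sets $K_i$ by a set of measure $o(1)$. With $Q_1=\sum Q_c$, we get for small $s$
\begin{equation}\label{e:decomp}
T=\cur D+R+\partial Q_1,\qquad \Mass(R)\leq2m,\qquad \Mass(Q_1)=o(1).
\end{equation}

\noindent\textbf{Step 2: the remainder.}
Let $X$ be the disjoint union of the triangulated boundaries $\partial c$. Working cell by cell, construct a local chain map from $X$ to $C_*$ which sends each vertex to a grid vertex nearest to its image under $\ell_c$. Let $Z$ be the image of the fundamental cycle of $X$. By Lemma \ref{l:lift}, the composition of this chain map with $\li$ is locally homotopic to the chain map given by the maps $\ell_c$. We obtain $\Xi\in\widehat\cS_n$ with
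\[
\partial\Xi=\li Z-\partial D,\qquad s^n(|\Xi|+|Z|)\leq C\eta .
\]
The current $R_1=R-\iota\Xi+H_2Z$ has mass at most $Cm$, and its boundary is the cellular chain $-Z$. By \eqref{e:FF}, $R_1=R_2+\partial Q'$ with $R_2$ cellular. Define
\[
\widehat S=\li R_2+\Xi,\qquad Q_2=H_2R_2-Q'.
\]
Then $\partial\widehat S=-\partial D$, and
\begin{equation}\label{e:S}
\iota\widehat S=R_2+\partial H_2R_2-H_2Z+\iota\Xi=R+\partial Q_2 .
\end{equation}
All these chains lie within distance $Cs$ of $\M$. All the admissible simplices involved are $Cs$-Lipschitz. Therefore
\begin{equation}\label{e:bounds}
s^n|\widehat S|+s^{-1}\Mass(Q_2)+\Mass(\partial Q_2)\leq Cm ,
\end{equation}
with $C$ independent of $\eta$, $\delta$ and the maps $f_i$.

If $G=\Z_2$, the cycle $P=D+\widehat S$ has area at most $\Mass(T)+Cm+o(1)$, and $T-\cur P=\partial(Q_1-Q_2)$. This proves the proposition in that case.

\medskip\noindent\textbf{Step 3: closing up with tubes.}
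Now let $G=\Z$, so that $m=\eta$, and write $\widehat S=(S,b)$. Then $b$ is a cycle and $\partial(D+S)=-\tu b$. By \eqref{e:decomp} and \eqref{e:S},
\begin{equation}\label{e:key}
T-\cur D-\cur S=\Theta b+\partial(Q_1-Q_2).
\end{equation}
The left-hand side is Lagrangian. Contracting with $\omega$ and using \eqref{e:H1}, we find
\[
b=\partial A,\qquad A=(-1)^ns^{-2}(Q_2-Q_1)\res\omega-H_1b .
\]
We estimate the three contributions to $\mathbb E\|\Pi_yA\|$ with Lemma \ref{l:sqrt} and \eqref{e:bounds}.
\begin{itemize}
\item By part (2), $Q_2$ contributes at most $C\eta s^{-n}$.
\item By part (1), applied to each cell of $b$, the term $H_1b$ contributes at most $C|b|\leq C\eta s^{-n}$.
\item By part (1) with $K=C/\delta$, each $Q_c$ contributes $o(1)$, since $s^{-n-1}\Mass(Q_c)=o(1)$. So $Q_1$ contributes $o(s^{-n})$.
\end{itemize}
Hence, for small $s$ and a suitable $y$, the real cellular chain $a=\Pi_yA$ satisfies $\partial a=b$ and $s^n\|a\|\leq C\eta$.

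In particular $b$ is a torsion class in $\mathcal U_0$, so $qb$ bounds an integral chain in $\mathcal K_s$. Integral cycles span the space of real cycles in any finite subcomplex. It follows that the solutions of $\partial a=b$ with coefficients in $\Z[1/q]$ are dense among the real ones, and we may take $a$ to be such a solution.

Lemma \ref{l:tubes} gives $W$ with $\partial W=\tu b$ and $\area(W)\leq C\eta$. Then $P=D+S+W$ is an admissible cycle of area at most $\Mass(T)+C\eta$. By \eqref{e:key}, $T-\cur P$ is the sum of $\partial(Q_1-Q_2)$ and the cycle $\Theta b-\cur W$, whose mass is at most $C\eta$. We conclude by the isoperimetric inequality.
\end{proof}

\subsection{Approximation of Lipschitz maps by immersions}
In this subsection $B_r$ is the ball of radius $r$ about the origin of $\R^n$. Let $\mathfrak F$ be the space of formal Legendrian immersions of $\overline B_4$, with the $C^\infty$ topology.

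\begin{lem}\label{l:uniform}
For every compact $\mathfrak C\subset\mathfrak F$ and $\delta\in(0,1)$ there is a compact $\mathfrak C'\subset\mathfrak F$ with the following property. Let $E\subset\overline B_3$ be compact, and let $(u,\Phi)\in\mathfrak C$ be holonomic on the open $\delta$-neighborhood of $E$. Then some element of $\mathfrak C'$ is holonomic on $B_1$ and agrees with $(u,\Phi)$ on $E$ and outside $B_2$.
\end{lem}

\begin{proof}
The triples $(u,\Phi,E)$ in the statement form a compact space, with the Hausdorff topology on $E$. So it suffices to solve the problem continuously on a neighborhood of each triple.

Fix a triple. Choose compact smooth domains $D'$ and $D$ in the $\delta$-neighborhood of $E$, with $E\subset\operatorname{int}D'$ and $D'\subset\operatorname{int}D$. Apply Theorem \ref{t:h}, and evaluate the homotopy at a time which depends on the point and equals $1$ on $B_1$ and $0$ outside $B_{3/2}$. This gives $(u^*,\Phi^*)$, holonomic on $B_1$ and equal to $(u,\Phi)$ near $D$ and outside $B_{3/2}$.

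Let $(v,\Psi,E')$ be a nearby triple. Then $E'\subset D'$, and on a fixed neighborhood of $D$ the map $v$ is a Legendrian immersion close to $u$. By the Legendrian neighborhood theorem, $u$ extends there to a contact immersion $\kappa$ of a neighborhood of the zero section of the $1$-jet bundle. Near $D$ we can write
\[
v=\kappa\circ j^1h\circ\psi ,
\]
where the function $h$ is close to zero, $\psi$ is close to the identity, and both depend continuously on $v$. Multiply $h$ and $\psi-\mathrm{id}$ by a fixed cutoff, equal to $1$ near $D'$ and supported in $\operatorname{int}D$. The result is a Legendrian immersion of $D$ that equals $v$ near $D'$ and $u$ near $\partial D$.

Extend it by $(u^*,\Phi^*)$ outside $D$. The extension is holonomic on $B_1$, equals $(v,\Psi)$ on $D'$, and is close to $(v,\Psi)$ outside $B_{3/2}$. On $B_2\setminus B_{3/2}$, interpolate linearly between it and $(v,\Psi)$ with a fixed cutoff. Project the second component back to the manifold of injective maps with Lagrangian image. Nothing changes on $D'$, and all these operations are continuous in the $C^\infty$ topology.
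\end{proof}

\begin{proof}[Proof of Theorem \ref{t:maps}]
The statement does not depend on the metrics. We use a metric $g_\M$ compatible with $\omega$, and fix a metric $g$ on $L$.

\medskip\noindent\textbf{Step 1: affine pieces.}
By Pansu's theorem \cite{Pan}, almost every $x\in L$ has the following property, in coordinates. It is a Lebesgue point of $df$, the tangent affine map $\ell$ is isotropic, and suitable lifts to $\He$ satisfy $d(\tilde f(y),\tilde\ell(y))=o(|y-x|)$.

Given $\eta>0$, perturb $\ell$ to an injective affine map $\ell'$ with Lagrangian image and the same value at $x$. We can arrange that $|d\ell'-d\ell|<\eta$, and that $d(\tilde f,\tilde\ell')\leq\eta r$ on $B_r(x)$ for all small $r$. The map equal to $\tilde\ell'$ on $B_{(1-\eta)r}(x)$ and to $\tilde f$ on $\partial B_r(x)$ has Lipschitz constant bounded independently of $\eta$ and $r$. Extend it to $B_r(x)$ by Theorem \ref{t:WY}.

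Letting $\eta\to0$ and using Vitali's covering theorem, we obtain isotropic maps $\varphi_j:L\to\M$ with a common Lipschitz constant $K\geq1$, such that $\varphi_j\to f$ uniformly and $d\varphi_j\to df$ in measure. Each $\varphi_j$ is a smooth immersion near a finite disjoint union $A_j$ of closed balls, and the measure of $L\setminus A_j$ tends to zero.

Interpolating between $\varphi_j^*g_\M$ and $K^2g$, choose a smooth metric $g_j\leq K^2g$ for which $\varphi_j$ is $1$-Lipschitz on $L$ and isometric near $A_j$. It now suffices to find Lagrangian immersions $f_j$ that equal $\varphi_j$ on $A_j$, have bounded Lipschitz constants for the metrics $g_j$, and satisfy $\sup d(f_j,\varphi_j)\to0$.

\medskip\noindent\textbf{Step 2: bounded formal solutions.}
A \emph{formal solution} is a smooth triple $(\varphi,\beta,F)$ as follows: $\varphi:L\to\M$ is a map, $\beta$ is a $1$-form with $d\beta=\varphi^*\omega$, and $F:TL\to\varphi^*T\M$ is fiberwise injective with Lagrangian image. It is holonomic where $\beta=0$ and $F=d\varphi$.

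By hypothesis, there is a continuous isometric bundle map with Lagrangian image covering $\varphi_j$. Since $\mathrm U(n)$ is connected and the components of $A_j$ are balls, we may take it equal to $d\varphi_j$ near $A_j$. Let $F^0_j$ be a smooth approximation of it with the same properties, covering a smooth map close to $\varphi_j$. Let $\chi$ be a cutoff equal to $1$ near $A_j$ and supported where $\varphi_j$ is smooth.

Now choose a scale $s=s_j\leq1/j$, so small that at this scale $g_j$ is almost Euclidean in $C^j$. We also require that, at this scale, $\chi$, $F_j^0$ and the restriction of $d\varphi_j$ to $\operatorname{spt}\chi$ are almost constant in $C^j$. Let $\{x_a\}$ be a maximal $s/2$-separated set for $g_j$. Put $e_a(x)=\exp_{x_a}(sx)$, and let $\psi_a$ be the Darboux chart at $\varphi_j(x_a)$. A formal solution close to $\varphi_j$ has \emph{local expressions} $((p,z),\Phi)\in\mathfrak F$, given by
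\[
p=s^{-1}\psi_a\circ\varphi\circ e_a,\qquad dz=p^*\lambda-s^{-2}e_a^*\beta,\quad z(0)=0,\qquad \Phi=s^{-1}d\psi_a\circ F\circ de_a .
\]
The two notions of holonomy agree. By the same formulas, a change of a local expression inside $B_2$ defines a new formal solution. We call a sequence of formal solutions, indexed by $j$, \emph{bounded} if all their local expressions lie in one compact subset of $\mathfrak F$. The transition maps between overlapping rescaled charts have bounded derivatives. So changing a bounded sequence on disjoint balls, by elements of a compact subset of $\mathfrak F$, gives a bounded sequence for large $j$.

We construct a bounded sequence as follows. Take a partition of unity $\chi_a$ subordinate to the balls $e_a(B_1)$, with the natural bounds at scale $s$, and set
\[
\varphi=\rho\Big(\chi\varphi_j+(1-\chi)\sum_a\chi_a\,\varphi_j(x_a)\Big).
\]
Obtain $F$ from $F_j^0$ by unitary parallel transport along short geodesics.

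To define $\beta$, let $\lambda_a=\psi_a^*\lambda$, and define $z_a$ near $x_a$ by $dz_a=\varphi_j^*\lambda_a$ and $z_a(x_a)=0$. Then $|z_a|\leq Cs^2$ on $e_a(B_{10})$. For neighboring $a$ and $b$, write $\lambda_a-\lambda_b=dh_{ab}$ near $\varphi_j(x_a)$, with the constant chosen so that $z_a-z_b=h_{ab}\circ\varphi_j$. Then $h_{ab}+h_{bc}=h_{ac}$. Within distance $Cs$ of $\varphi_j(x_a)$ we have $|h_{ab}|\leq Cs^2$ and $|dh_{ab}|\leq Cs$, and the higher derivatives are bounded. The local formulas
\[
\beta=\varphi^*\lambda_a-d\Big(\sum_b\chi_b\,h_{ab}\circ\varphi+\chi\sum_b\chi_bz_b\Big)
\]
agree on overlaps. They define a smooth form with $d\beta=\varphi^*\omega$. Near $A_j$ the function in brackets equals $z_a$, so $\beta=0$ there. By the choice of $s_j$, the sequence $(\varphi,\beta,F)$ is bounded. Taking $s_j$ small, it is also holonomic, with $\varphi=\varphi_j$, on the $s$-neighborhood of $A_j$.

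\medskip\noindent\textbf{Step 3: making them holonomic.}
Color the points $x_a$ with $\nu=\nu(n)$ colors, so that balls $e_a(B_4)$ of the same color are disjoint. Let $E_i$ be the union of $A_j$ and of the balls $e_a(\overline B_{1/2})$ of the first $i$ colors. Suppose that we have a bounded sequence which is holonomic on the $2^{-i}s$-neighborhood of $E_i$. Step 2 provides one for $i=0$.

In each ball of color $i+1$, apply Lemma \ref{l:uniform} with $\delta=2^{-i-2}$. For $E$ take the part of $\overline B_3$ that corresponds to the closed $2^{-i-1}s$-neighborhood of $E_i$. The new sequence is bounded, unchanged on $A_j$, and holonomic on the $2^{-i-1}s$-neighborhood of $E_{i+1}$.

After $\nu$ steps we have Lagrangian immersions $f_j$, since $E_\nu=L$. Boundedness gives $|df_j|_{g_j}\leq C'$ and $d(f_j,\varphi_j)\leq C's_j$, with $C'$ independent of $j$.
\end{proof}

\section{Proof of the theorems}\label{s:proof}

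Let $X$ be a space with a map to $\M$. A class in $H_n(X,G)$ is \emph{formally Lagrangian} if it equals $h_*[L]$ for a map $h:L\to X$ of a closed manifold, oriented if $G=\Z$, such that $TL\otimes\C$ is stably isomorphic to the pullback of $T\M$. For complex bundles of rank $n$ over an $n$-manifold, stable isomorphism implies isomorphism.

\begin{pro}\label{p:smooth}
Let $P$ be an admissible $n$-cycle. If $G=\Z$, assume that its class in $H_n(Y_k,\Z)$ is formally Lagrangian. Then $\cur P$ is a flat limit of immersed Lagrangians, oriented if $G=\Z$, whose areas converge to $\area(P)$. They can be chosen embedded if $G=\Z_2$ or if $n$ is odd.
\end{pro}

\begin{proof}
Let $X_P$ be the $\Delta$-complex formed by the simplices of $P$ and their faces. We first find a finite $n$-dimensional complex $X\supset X_P$ and an isotropic extension $\varphi:X\to\M$ of the given map, such that $[P]\in H_n(X,G)$ is formally Lagrangian. If $G=\Z_2$, Theorem \ref{t:Thom} shows that $X=X_P$ works.

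If $G=\Z$, let $h:L\to Y_k$ represent the class of $P$ as in the definition. Triangulate $L$ and write $P=h_\sharp L+\sum\pm\partial\Delta_i$, with singular $(n+1)$-simplices $\Delta_i$. Let $X$ consist of the simplices of dimension at most $n$ that occur in $P$, in $h$ or as faces of the $\Delta_i$, together with their faces. The pullback of $T\M$ is trivial on each sphere $\partial\Delta_i$, so each $[\partial\Delta_i]$ is formally Lagrangian in $X$. Hence so is $[P]$. By Lemma \ref{l:hor}, the map $X\to Y_k$ can be made horizontal by a homotopy relative to $X_P$. Its projection is $\varphi$.

In either case we now have $h:L\to X$ with $h_*[L]=[P]$ and with the bundle condition. Write $P=\sum m_\sigma\sigma$. After a homotopy, $h$ is Lipschitz, and each $n$-simplex $\sigma$ contains a small disc whose preimage is a finite union of discs, each mapped diffeomorphically. Since $\dim X=n$, their number, counted with signs in $G$, is $m_\sigma$.

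If two of these discs cancel, remove a smaller concentric disc from each and identify the two boundary spheres through $h$. This is a $0$-surgery over $X$, and it respects orientations when $G=\Z$. Its trace is obtained from $L$, up to homotopy, by attaching an arc. As the stable unitary group is connected, the stable bundle isomorphism extends over the trace. So the bundle condition persists, and we may assume that exactly $|m_\sigma|$ discs remain over each $\sigma$.

Compose $h$ with a Lipschitz self-map of $X$, homotopic to the identity, that expands a smaller disc in each $\sigma$ onto $\sigma$ and sends the rest of $X$ to the $(n-1)$-skeleton. Then $f=\varphi\circ h$ is isotropic, and
\[
f_\sharp\cur L=\cur P,\qquad \area(f)=\area(P),\qquad f^*T\M\cong TL\otimes\C .
\]
The immersions given by Theorem \ref{t:maps} converge to $f$ in area, by dominated convergence, and in flat norm, by the homotopy formula. After a small Lagrangian perturbation, their only self-intersections are finitely many transverse double points. If $G=\Z_2$ or $n$ is odd, Theorem \ref{t:Pol} removes these with an arbitrarily small change in area and in flat norm.
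\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mod2}]
Combine Propositions \ref{p:lip} and \ref{p:smooth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:int}]
Clearly (a) implies (b). A Lagrangian cycle that bounds a current of small mass has small flux, so (b) implies (c).

Assume (c). Take $P$ close to $T$ as in Proposition \ref{p:lip}, and an oriented immersed Lagrangian $L$ in $\tau$ with $\Flux(T-L)$ small. By Lemma \ref{l:BS}, we may assume that $L$ has a horizontal lift $\tilde L$ to the same $Y_k$ as $P$. The flux of $\cur P-L$ is small, and it is rational by Lemma \ref{l:flux}. Lemma \ref{l:smallflux} gives an admissible cycle $W$ of small area such that the projection of $P+W-\tilde L$ has zero flux.

By Lemma \ref{l:flux} again, $P+W$ is homologous to $\tilde L$ in some $Y_{tk}$. Its class is therefore formally Lagrangian. Proposition \ref{p:smooth}, applied to $P+W$, gives (a) and the last assertion of the theorem.
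\end{proof}

\begin{proof}[Proof of Corollary \ref{c:criteria}]
It suffices to show that the cycle $P$ of Proposition \ref{p:lip} has a formally Lagrangian class in some $Y_{tk}$.

In (1), $Y_k$ is homotopy equivalent to a circle, so $H_n(Y_k,\Z)=0$.

In (2) and (3), represent $[P]$ by a connected oriented manifold \cite{Thom}, which is stably parallelizable. The pullback of $T\M$ has zero first Chern class, so it is trivial in these dimensions. The condition in (2) is necessary because $\det_\C(TL\otimes\C)$ is trivial when $L$ is oriented.

In (4), let $\tilde L$ be a horizontal lift of an immersed Lagrangian in $\tau$. By \eqref{e:Gysin}, $[P]-[\tilde L]=\pi^!\gamma$ for some $\gamma$. By Lemma \ref{l:rational}, a positive multiple $t\gamma$ is represented by an oriented manifold $V$ with $TV\otimes\C$ stably isomorphic to the pullback of $T\M$. The pullback of $Y_{tk}$ to $V$ is a manifold with tangent bundle $TV\oplus\R$, and it represents $\pi^!(t\gamma)$. Together with $\tilde L$, it shows that $[P]$ is formally Lagrangian in $Y_{tk}$.
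\end{proof}

\section{Optimality of the construction}\label{s:opt}

Normalize the Fubini--Study form on $\C\mathbb P^3$ so that a line has area one. The flux of a Lagrangian boundary $\partial Q$ is then $Q(\omega^2)\in\R/\Z$.

\begin{thm}\label{t:sharp}
There are Lagrangian integral cycles in $\C\mathbb P^3$, of arbitrarily small mass, which are not flat limits of oriented immersed Lagrangians, although they are homologous to the Clifford torus.
\end{thm}

\begin{proof}
All $3$-cycles in $\M=\C\mathbb P^3$ are null-homologous. Let $L$ be an oriented immersed Lagrangian, and regard $(\M,L)$ as a pair by means of the mapping cylinder. Choose $Q\in H_4(\M,L;\Z)$ with boundary $[L]$. The form $\omega$ defines a relative real class $\tilde\omega$. Since $\det_\C T\M$ is trivial on $L$, the class $c_1=4[\omega]$ has a relative integral lift $\tilde c$. The cup product of two relative classes is unchanged if one factor is replaced by its absolute class. Therefore
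\[
4\langle\tilde\omega\cup[\omega],Q\rangle=\langle\tilde\omega\cup\tilde c,Q\rangle=\langle[\omega]\cup\tilde c,Q\rangle\in\Z .
\]
So the flux of $L$ lies in $\frac14\Z/\Z$, and the same holds for flat limits of such Lagrangians. On the other hand, for every large $k$, Lemma \ref{l:smallflux} gives a Lagrangian cycle of flux $1/k$ and mass at most $Ck^{-1/2}$.
\end{proof}

\begin{remark}
For $n=2$, immersions cannot be replaced by embeddings in Theorem \ref{t:int}. Let $\tau$ be twice the class of the antidiagonal in $S^2\times S^2$, with factors of equal area. Corollary \ref{c:criteria}(2) applies to $\tau$. Each component of an embedded oriented Lagrangian represents a multiple of the antidiagonal, and by disjointness at most one of these multiples is nonzero. So an embedded representative of $\tau$ would have a component of Euler characteristic $-\tau\cdot\tau=8$, which is impossible.
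\end{remark}

\appendix
\section{Homotopy type of the Lagrangian Thom spectrum}\label{s:app}

Let $X$ be a finite complex with a complex vector bundle $E$. Let $B\to X$ be the pullback of the complexification fibration $BO\to BU$ under the classifying map of $E$. Its fiber is $\mathrm U/\mathrm O$. Let $\mathbf M$ be the Thom spectrum of the negative of the universal stable real bundle over $B$, taken with virtual rank zero, and let $u$ be its Thom class.

By the Pontryagin--Thom construction, $\pi_j\mathbf M$ is the bordism group of maps $h:L^j\to X$ together with a stable isomorphism $TL\otimes\C\cong h^*E$. For $x\in H^j(X,\Z_2)$, the class $xu$ takes the value $\langle h^*x,[L]\rangle$ on such an element. The following is the analog of Thom's realization theorem for mod 2 classes \cite{Thom}.

\begin{thm}\label{t:Thom}
Every class in $H_j(X,\Z_2)$ is of the form $h_*[L]$, where $L$ is a closed manifold and $TL\otimes\C$ is stably isomorphic to $h^*E$.
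\end{thm}

\begin{proof}
All cohomology is mod 2, and $\mathcal A$ is the Steenrod algebra. Let $\mathbf M_0$ be the spectrum $\mathbf M$ for $X$ a point. It is classical that
\[
H^*(\mathrm U/\mathrm O)=\Z_2[w_1,w_2,\dots]/(w_1^2,w_2^2,\dots);
\]
see \cite{MT}. The Whitney sum makes $H^*(\mathbf M_0)$ a connected $\mathcal A$-module coalgebra.

The primitive elements of $\mathcal A$ are spanned by the Milnor operations, one in each degree $d=2^{i+1}-1$. Such an operation multiplies $u$ by the $d$-th Newton polynomial in the classes $w_l$. As $d$ is odd, this polynomial equals $w_d$ modulo decomposables, so it is nonzero. The coalgebra map $\mathcal A\to H^*(\mathbf M_0)$, $a\mapsto au$, is thus injective on primitives, and hence injective. By the theorem of Milnor and Moore \cite[Theorem 4.4]{MM}, $H^*(\mathbf M_0)$ is a free $\mathcal A$-module. Choose a homogeneous basis $\{e_\mu\}$ with $e_0=u$.

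The classes $w_l$ are defined on $B$, so each $e_\mu$ extends to $\mathbf M$. Let $\{x_\nu\}$ and $\{a_I\}$ be homogeneous additive bases of $H^*(X)$ and of $\mathcal A$. By the Leray--Hirsch theorem, the classes $x_\nu\,a_Ie_\mu$ form an additive basis of $H^*(\mathbf M)$. By the Cartan formula, $a_I(x_\nu e_\mu)$ differs from $x_\nu\,a_Ie_\mu$ by terms whose factor from $H^*(X)$ has higher degree. So the classes $x_\nu e_\mu$ form a free $\mathcal A$-basis of $H^*(\mathbf M)$.

These classes define a map from $\mathbf M$ to a product of mod 2 Eilenberg--MacLane spectra, which is an isomorphism in mod 2 cohomology. Both spectra are connective and of finite type, so this map is surjective on homotopy groups. The classes $x_\nu u$ belong to the basis. Hence every linear functional on $H^j(X)$ is realized by an element of $\pi_j\mathbf M$.
\end{proof}

\begin{lem}\label{l:rational}
Suppose that $c_{2i+1}(E)$ is torsion whenever $4i+2\leq j$. Then every class in $H_j(X,\Z)$ has a positive multiple of the form $h_*[V]$, where $V$ is closed and oriented and $TV\otimes\C$ is stably isomorphic to $h^*E$.
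\end{lem}

\begin{proof}
Replace $BO$ by $BSO$ in the definition of $B$ and $\mathbf M$. The rational Hurewicz theorem and the Thom isomorphism give $\pi_j\mathbf M\otimes\Q\cong H_j(B,\Q)$. So it suffices to show that $H^j(X,\Q)\to H^j(B,\Q)$ is injective.

The algebra $H^*(\mathrm U/\mathrm{SO},\Q)$ is exterior on classes of degree $4i+1$, which transgress to $c_{2i+1}(E)$ \cite{MT}. By hypothesis, those of degree less than $j$ are permanent cycles in the Serre spectral sequence. Hence no nonzero differential reaches $H^j(X,\Q)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCD} F. Almgren, W. Browder, G. Caldini, C. De Lellis, \emph{Optimal smooth approximation of integral cycles}, arXiv:2411.17678.

\bibitem{Aud} M. Audin, \emph{Cobordismes d'immersions lagrangiennes et legendriennes}, Travaux en Cours 20, Hermann, 1987.

\bibitem{BWY} G. Basso, S. Wenger, R. Young, \emph{Undistorted fillings in subsets of metric spaces}, Adv. Math. 423 (2023).

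\bibitem{Cal} G. Caldini, \emph{On smooth approximation of integral cycles mod 2}, arXiv preprint, 2025.

\bibitem{CS} G. Caldini, A. Skorobogatova, \emph{$\Z_k$-smooth approximation of mod $k$ integral cycles}, arXiv:2610.20499.

\bibitem{DHL} B. Dai, C.-I. Ho, T.-J. Li, \emph{Nonorientable Lagrangian surfaces in rational 4-manifolds}, Algebr. Geom. Topol. 19 (2019).

\bibitem{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Gro} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{GroCC} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{Lees} J. A. Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. 43 (1976).

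\bibitem{Li} Y. Li, \emph{Thomas--Yau conjecture and holomorphic curves}, arXiv preprint, 2022.

\bibitem{LSW} F. Lin, M. Shoshan, C. Wang, \emph{On a problem posed by Brezis and Mironescu}, arXiv:2603.07877.

\bibitem{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem{MT} M. Mimura, H. Toda, \emph{Topology of Lie groups, I and II}, Transl. Math. Monogr. 91, Amer. Math. Soc., 1991.

\bibitem{Pan} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem{Pol} L. Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. 1 (1991).

\bibitem{Qiu} W. Qiu, \emph{Non-orientable Lagrangian surfaces with controlled area}, Math. Res. Lett. 8 (2001).

\bibitem{SW1} R. Schoen, J. Wolfson, \emph{Minimizing volume among Lagrangian submanifolds}, Proc. Sympos. Pure Math. 65, Amer. Math. Soc., 1999.

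\bibitem{SW2} R. Schoen, J. Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. 58 (2001).

\bibitem{Thom} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).

\bibitem{WY} S. Wenger, R. Young, \emph{Lipschitz extensions into jet space Carnot groups}, Math. Res. Lett. 17 (2010).

\bibitem{Wh84} B. White, \emph{Mappings that minimize area in their homotopy classes}, J. Differential Geom. 20 (1984).

\bibitem{Wh99} B. White, \emph{The deformation theorem for flat chains}, Acta Math. 183 (1999).

\bibitem{Wol} J. Wolfson, \emph{Lagrangian homology classes without regular minimizers}, J. Differential Geom. 71 (2005).

\bibitem{You} R. Young, \emph{Filling inequalities for nilpotent groups through approximations}, Groups Geom. Dyn. 7 (2013).

\end{thebibliography}

\end{document}
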